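\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\RE}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}
\title{Optimal Trade-offs for Approximate Polytope Membership\\ and Nearest-Neighbor Searching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a convex polytope in $\RE^{d+1}$ defined by $n$ halfspaces, with $d$ constant, we wish to decide quickly, up to an error $\eps$, whether a query point lies inside. Approximate nearest-neighbor searching in $\RE^d$ is a closely related problem. Write the space as $n/\eps^{\sigma}$ and the query time as $1/\eps^{\tau}$. The best known trade-off is the line $\sigma+\tau=d/2$.

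We give a deterministic data structure that is optimal in a natural model, in every dimension and along the whole trade-off. Up to an arbitrarily small loss, it attains every pair $(\sigma,\tau)$ that is attainable by certifying answers with stored simplices and their lists of input points. This holds even against schemes that are charged nothing for finding their certificates. For large $d$ we also determine the optimal curve explicitly, to within a factor of $1.1$. It lies far below the line, and at the fast-query end it obeys a cube-root law. The upper bound rests on a count of flags of Macbeath regions, and the lower bound on polytopes built from quaternions and octonions. The data structure extends to nearest neighbors in $\RE^d$, and the lower bounds to nearest neighbors in $\RE^{d+1}$.
\end{abstract}

\section{Introduction}\label{s:intro}

Testing a point against many linear constraints is one of the basic search problems of geometry. Let $P$ be a family of $n$ points in $\RE^{d+1}$, where $d$ is a constant, and let
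\[
K=\{q:\ang{p,q}\le1\text{ for all }p\in P\}.
\]
We assume that $K$ is \emph{well rounded}, meaning that $P$ and $K$ lie within a constant distance of the origin. An affine transformation puts any full-dimensional polytope in this position. For $0<\eps\le1/2$, an \emph{$\eps$-approximate membership query} must accept if $q\in K$ and reject if $q\notin(1+\eps)K$. We work in dimension $d+1$ because this is where nearest-neighbor searching in $\RE^d$ lands after lifting.

Dudley~\cite{Dud} showed that $O(1/\eps^{d/2})$ halfspaces suffice to approximate $K$. Following their quadtree-based solution~\cite{AFM18}, Arya, da Fonseca, and Mount~\cite{AFM17a} used a hierarchy of Macbeath regions to answer queries in $O(\log\frac1\eps)$ time within this amount of space. Fast preprocessing came in~\cite{AFM17b}, and an interpretation through Hilbert geometry in~\cite{AbM}. The space bound is optimal as a function of $\eps$ alone, but the instances showing this have $n\approx1/\eps^{d/2}$.

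Applications depend instead on the space \emph{per input element}. Suppose that the space is about $n/\eps^\sigma$ and the query time about $1/\eps^\tau$ (plus $\log n$, for nearest neighbors). A long line of work on approximate nearest neighbors~\cite{AMNSW,Har01,AMM,AFM18} led to the trade-off $\sigma+\tau=d/2$ of~\cite{AFM17a}. Chan~\cite{Chan} reached essentially the point $\sigma=\tau=d/4$ by a different method. We know of no better published exponent for large $d$. The lower bounds of~\cite{AMM} concern subdivisions into boxes, and do not apply to these structures. The question we address is what the best trade-off is.

Lower bounds of this size require a model. A \emph{certificate scheme} for $(K,\eps)$ is a family of pairs $(\Delta,L)$, where $\Delta$ is a simplex of any dimension and $L$ is a nonempty list of points of $P$ lying in $\Delta$. The scheme has \emph{cost} $t$ if for every $q\in K$ there are at most $t$ pairs whose lists cover $P$ and whose simplices lie in the halfspace $\{p:\ang{p,q}\le1+\eps\}$. These pairs prove that $q\in(1+\eps)K$. The \emph{size} of the scheme is the number of pairs, and its \emph{weight} is the total length of the lists.

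The scheme may depend on $P$ in any way, and nothing is charged for building it or for finding the right pairs. Partition trees and hierarchies of bounding boxes on $P$ are certificate schemes. So is any table that locates $q$ in a constant-complexity polytope inside $(1+\eps)K$, as one sees by triangulating a polar body. In this way the structure of~\cite{AFM17a} gives cost $O(1)$ and size $O(1/\eps^{d/2})$. The model is in the spirit of the partition graphs of Erickson~\cite{Eri} and the list-of-points model of Andoni \textit{et al.}~\cite{ALRW}.

Call a pair $\sigma,\tau\ge0$ \emph{feasible} if, for every $\alpha>0$, all well-rounded polytopes have schemes of weight $O(n/\eps^{\sigma+\alpha})$ and cost $O(1/\eps^{\tau+\alpha})$. Call it \emph{weakly feasible} if this holds with size in place of weight. Our main result is that whatever is feasible can be built and searched efficiently.

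\begin{thm}\label{thm:main}
Let $(\sigma,\tau)$ be feasible and let $\alpha>0$. There is a deterministic data structure for $\eps$-approximate membership in well-rounded polytopes with
\[
\text{Query time: }O\!\left(\frac1{\eps^{\tau+\alpha}}\right)\quad\text{and}\quad\text{Space and preprocessing: }O\!\left(\frac n{\eps^{\sigma+\alpha}}\right).
\]
The structure defines a certificate scheme whose cost and weight obey the same bounds. The set of feasible pairs is convex, and it is symmetric under exchanging $\sigma$ and $\tau$.
\end{thm}

The second theorem locates the feasible set. For integers $g\ge2$ and real $\lambda\ge1$, let
\[
v_g(\lambda)=\Big(1+\frac1g+\frac{g+1}{2\lambda}\Big)^{-1}\qquad\text{and}\qquad v(\lambda)=\max_{g\ge2}v_g(\lambda).
\]
Call $(\sigma,\tau)$ \emph{admissible} if $\sigma+\lambda\tau$ and $\tau+\lambda\sigma$ are both at least $\frac d2v(\lambda)$ for every $\lambda\ge1$.

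\begin{thm}\label{thm:curve}
\begin{enumerate}
\item[(a)] Every admissible pair is feasible.
\item[(b)] Let $m,g\ge1$ be integers and let $\kappa\in\{1,2,4,8\}$, with $g=1$ if $\kappa=8$. Every weakly feasible pair satisfies
\[
\sigma+m\tau\ \ge\ \frac{\kappa mg}2\left\lfloor\frac d{d_0}\right\rfloor,\qquad\text{where }d_0=\kappa\Big(mg+m+\binom{g+1}2\Big)+g.
\]
\item[(c)] Let $d$ be sufficiently large. If $(\sigma,\tau)$ is feasible, or is weakly feasible with $\sigma\ge\tau$, then $(1.1\sigma,1.1\tau)$ is admissible.
\end{enumerate}
\end{thm}

Suppose that $\sigma\ge\tau$. By the Cauchy--Schwarz inequality, the pair is admissible if $\sqrt{\sigma/g}+\sqrt{\tau/2}\ge\sqrt{d/(2g+2)}$ for all $g\ge2$. By H\"older's inequality, it is enough that
\[
\sigma^{1/3}+(\tau/2)^{1/3}\ge(d/2)^{1/3}.
\]
The first condition gives the following values.
\begin{center}
\begin{tabular}{l|ccccc}
$\tau/d$&$0$&$0.001$&$0.01$&$0.05$&$1/12$\\\hline
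$\sigma/d$ in \cite{AFM17a}&$0.5$&$0.499$&$0.49$&$0.45$&$5/12$\\
$\sigma/d$ here&$0.5$&$0.365$&$0.242$&$0.126$&$1/12$
\end{tabular}
\end{center}
Part~(b) with $\kappa=8$ and $m=1$ shows that the least possible $\sigma+\tau$ lies between $4\lfloor d/25\rfloor$ and $d/6$. For $d\in\{4,7,13,25\}$ it lies between $(d-1)/6$ and $d/6$. At the fast-query end, put $x=(\tau/d)^{1/3}$ and take $g\approx1/x$ and $m\approx1/(2x^2)$ in~(b). This shows that, as $d\to\infty$ and then $x\to0$, the optimal $\sigma$ is $\frac d2(1-(3+o(1))x)$. In particular, the exponent $d/2$ of~\cite{AFM17a} is asymptotically optimal for logarithmic query time.

The same trade-offs hold for nearest neighbors.

\begin{thm}\label{thm:ann}
Let $(\sigma,\tau)$ be feasible and let $\alpha>0$. Euclidean $\eps$-approximate nearest neighbor queries on $n$ points in $\RE^d$ can be answered with
\[
\text{Query time: }O\!\left(\log n+\frac1{\eps^{\tau+\alpha}}\right)\quad\text{and}\quad\text{Space: }O\!\left(\frac n{\eps^{\sigma+\alpha}}\right),
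\]
after $O(n\log n+n/\eps^{\sigma+\alpha})$ preprocessing. Conversely, every pair attained by certificate schemes for nearest neighbors in $\RE^{d+1}$ (Section~\ref{s:ann}) is feasible.
\end{thm}

There are limits to these results. The lower bounds hold in the stated model, not for all algorithms. Theorem~\ref{thm:main} attains the optimal curve but gives no closed form for it. If schemes are charged by size and $\sigma<\tau$, we do not determine the optimum. The hidden constants depend on $d$, $\sigma$, $\tau$, and $\alpha$, and they are large. We assume a real RAM with floor and logarithm, and $\log$ is to base $2$.

Section~\ref{s:prelim} develops the geometry, and Section~\ref{s:tiles} uses it to cover nearly tight pairs of constraints and queries by rectangles. Section~\ref{s:ds} builds the data structure from such covers. Section~\ref{s:lower} proves optimality and the lower bounds, and Section~\ref{s:ann} treats nearest neighbors.

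\section{Geometric Preliminaries}\label{s:prelim}

\subsection{Configurations and Canonical Form.}

A \emph{configuration} consists of two nonempty finite families $A$ and $B$, with elements $a=(x_a,u_a)$ and $b=(y_b,v_b)$ in $\RE^d\times\RE$, such that every \emph{slack}
\[
s(a,b)=u_a+v_b-\ang{x_a,y_b}
\]
lies in $[0,1]$. Think of $A$ as the constraints and of $B$ as the queries. Fix $0<\delta\le1/2$. A pair $(a,b)$ is \emph{near} if $s(a,b)\le\delta$. A \emph{$C$-tile} is a nonempty product $A'\times B'\subseteq A\times B$ on which all slacks are at most $C\delta$. Throughout, $C$ and hidden constants are independent of $\delta$ and of the configuration, except in Section~\ref{s:ds}, where $\delta$ is fixed.

\begin{lem}\label{lem:canon}
Without changing any slack, we may assume that $x_a\in[-1,1]^d$, $y_b\in[-2,2]^d$, and $|u_a|,|v_b|\le1$. There is then a convex function $f$ on $\RE^d$, with Legendre transform $f^*$, such that $f(x_a)\le u_a$ and $f^*(y_b)\le v_b$ for all $a,b$, and both functions are within $2d+1$ of $\|\cdot\|^2/2$.
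\end{lem}

\begin{proof}
Fix $a_0$ and $b_0$. We have
\[
s(a,b)=s(a,b_0)+\big(s(a_0,b)-s(a_0,b_0)\big)-\ang{x_a-x_{a_0},\,y_b-y_{b_0}}.
\]
Take the first two terms as the new $u_a$ and $v_b$. The inner product lies in $[-2,2]$. Among the vectors $x_a-x_{a_0}$, choose a basis of their span of maximum volume. Replace $x_a$ by the coordinates of $x_a-x_{a_0}$ in this basis, and $y_b$ by the inner products of $y_b-y_{b_0}$ with the basis vectors, padding with zeros. This gives the stated ranges. Now let $f(x)$ be the maximum of $\|x\|^2/2-2d-1$ and all the functions $\ang{x,y_b}-v_b$. The inequalities for $f$ are immediate, and conjugation gives those for $f^*$.
\end{proof}

Define
\[
G(x,y)=\delta+f(x)+f^*(y)-\ang{x,y}.
\]
This function is convex in each argument, and its minimum over either argument is $\delta$. It is within $O(1)$ of $\|x-y\|^2/2$. The slack is the sum of the nonnegative terms $G(x_a,y_b)-\delta$, $u_a-f(x_a)$, and $v_b-f^*(y_b)$. Hence, if each of $a$ and $b$ belongs to some near pair, then
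\begin{equation}\label{eq:G}
G(x_a,y_b)-\delta\ \le\ s(a,b)\ \le\ G(x_a,y_b)+\delta.
\end{equation}

\subsection{Macbeath Regions.}

Write $x\preceq_cx'$ if $G(x,y)\le c\,G(x',y)$ for all $y$. Informally, every cap that contains $x'$ contains $x$ after a constant expansion. Write $x\sim_cx'$ if both $x\preceq_cx'$ and $x'\preceq_cx$. Let $\Omega=[-2,2]^d$ and $D(x)=\{y:G(x,y)\le2\delta\}$. The next lemma is a functional version of the known correspondence between Macbeath regions and caps of the polar body~\cite{AAFM}.

\begin{lem}\label{lem:mac}
For each $x\in\Omega$ there is a parallelepiped $M(x)$ such that $x'\sim_2x$ for all $x'\in M(x)$, and $\vol\,M(x)\cdot\vol\,D(x)$ is at least a constant times $\delta^d$. Both sets lie within a constant distance of the origin.
\end{lem}

\begin{proof}
Choose $y_0$ with $G(x,y_0)=\delta$. The set $D(x)$ is compact and convex, with $y_0$ in its interior. Choose $y_1,\dots,y_d\in D(x)$ to maximize $V=|\det(y_1-y_0,\dots,y_d-y_0)|$, and let
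\[
M(x)=\{x+h:|\ang{h,y_i-y_0}|\le\delta/(4d)\text{ for }1\le i\le d\}.
\]
Then $\vol\,M(x)=(\delta/2d)^d/V$ and $\vol\,D(x)\ge V/d!$.

Let $x+h\in M(x)$. By Cramer's rule, $|\ang{h,y-y_0}|\le\delta/4$ for $y\in D(x)$. For any other $y$, convexity shows that $y_0+(y-y_0)\delta/G(x,y)$ lies in $D(x)$. Thus $|\ang{h,y-y_0}|\le G(x,y)/4$ for all $y$. We can write
\[
G(x+h,y)=G(x,y)-\ang{h,y-y_0}+\eta,
\]
with $\eta$ independent of $y$. Minimizing both sides over $y$ gives $0\le\eta\le\delta/4$. So the ratio $G(x+h,y)/G(x,y)$ lies in $[3/4,3/2]$. Both sets are bounded because $G$ grows quadratically and $G(x+h,y_0)\le2\delta$.
\end{proof}

Let $\mathcal X\subset\Omega$ be a maximal set with no two distinct points related by $\sim_4$. The regions $M(x)$ for $x\in\mathcal X$ are disjoint, so $\mathcal X$ is finite. For $x\in\Omega$ fix $[x]\in\mathcal X$ with $[x]\sim_4x$, taking $[x]=x$ on $\mathcal X$. Exchanging $f$ and $f^*$ defines $M(y)$, $D(y)$, $\mathcal Y$, and $[y]$ on the query side.

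\begin{lem}\label{lem:avg}
Suppose that $G(x_i,y_0)\le c\delta$ for $1\le i\le k$, and let $\bar x$ be the mean of the $x_i$. For all $y$,
\[
G(\bar x,y)\ \le\ \frac1k\sum_iG(x_i,y)\ \le\ c\,G(\bar x,y).
\]
\end{lem}

\begin{proof}
The difference between the first two expressions is $\frac1k\sum_if(x_i)-f(\bar x)$, which is nonnegative and independent of $y$. Setting $y=y_0$ shows that it is at most $(c-1)\delta$.
\end{proof}

\subsection{Counting Flags.}

The analytic input is an operator bound, which we prove by complex interpolation in the manner of Stein~\cite{Ste}.

\begin{lem}\label{lem:L2}
For $c\ge1$ and bounded measurable functions $\varphi,\psi\ge0$ of compact support,
\[
\iint_{G(x,y)\le c\delta}\varphi(x)\psi(y)\,dx\,dy\ \le\ e^c(2\pi\delta)^{d/2}\|\varphi\|_2\|\psi\|_2.
\]
\end{lem}

\begin{proof}
Let $F(z)=z^{d/2}\iint\varphi(x)\psi(y)e^{-zG(x,y)}dx\,dy$. This is holomorphic for $\mathrm{Re}\,z>0$ and continuous up to the boundary. Since $G\ge0$, it grows at most polynomially. For $z=it$, the kernel is $e^{it\ang{x,y}}$ times a unimodular function of $x$ and a unimodular function of $y$. Plancherel's theorem therefore gives $|F(it)|\le(2\pi)^{d/2}\|\varphi\|_2\|\psi\|_2$. By the Phragm\'en--Lindel\"of principle, this bound holds throughout the half-plane. Take $z=1/\delta$.
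\end{proof}

For constants $k,c\ge1$, a \emph{flag} is a tuple $(z_1,\dots,z_k,y)\in\mathcal X^k\times\mathcal Y$ with $z_1\preceq_c\dots\preceq_cz_k$ and $G(z_k,y)\le c\delta$. The familiar bound of $O(1/\delta^{d/2})$ on the number of Macbeath regions turns out to hold for entire flags.

\begin{lem}\label{lem:flag}
The number of flags is $O(1/\delta^{d/2})$.
\end{lem}

\begin{proof}
Associate with a flag the set
\[
D(z_1)\times M(z_1)\times\dots\times D(z_k)\times M(z_k)\times M(y)\times D(y),
\]
and write its elements as $(y_1,x_1,\dots,y_{k+1},x_{k+1})$. Different flags give disjoint sets. By Lemma~\ref{lem:mac}, each has volume at least a constant times $\delta^{d(k+1)}$.

In such a sequence $G(x_i,y_i)\le4\delta$ for all $i$. For $i<k$ we have $G(x_i,y_{i+1})\le2c\,G(z_{i+1},y_{i+1})\le4c\delta$, and $G(x_k,y_{k+1})\le4G(z_k,y)\le4c\delta$. So the sequence is a path with $2k+1$ edges in the relation $G\le4c\delta$, and it stays in a fixed ball. The total volume of such paths is obtained by applying the operator of Lemma~\ref{lem:L2} and its adjoint alternately, $2k+1$ times in all, to the indicator of the ball, and integrating over the ball. It is therefore $O(\delta^{d(2k+1)/2})$. Dividing the two volumes gives the bound.
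\end{proof}

\section{Covering by Tiles}\label{s:tiles}

We would like to cover the near pairs by tiles so that each constraint is in about $1/\delta^\sigma$ tiles and each query in about $1/\delta^\tau$. The following condition captures when this is possible. Call $(\sigma,\tau)$ \emph{dense} if for every $\alpha>0$ there is a constant $C$ with this property. For every configuration, every $\delta$, every nonempty set $E$ of near pairs, and every $\theta\in[0,1]$, some $C$-tile $T=A'\times B'$ satisfies
\begin{equation}\label{eq:dense}
\frac{|E\cap T|}{|E|}\ \ge\ \frac{\delta^{\theta\sigma+(1-\theta)\tau}}{C\,N^\alpha}\left(\frac{|A'|}{|A|}\right)^{\theta}\left(\frac{|B'|}{|B|}\right)^{1-\theta},\qquad\text{where }N=\frac{|A||B|}\delta.
\end{equation}
The dense pairs form a symmetric set, because $A$ and $B$ play the same role. They form a convex set, because for each $\theta$ we may use whichever of two dense pairs has the smaller value of $\theta\sigma+(1-\theta)\tau$. We will prove that a pair is dense if and only if it is feasible.

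\subsection{Admissible Pairs are Dense.}

We first construct a random tile of small information cost, in the sense of communication complexity~\cite{BBCR}. Below, $H$ is entropy and $I$ is mutual information. The tiles come from averaging several constraints that are near the same query. This parallels Zak's study of higher secant varieties~\cite{Zak}, though we use none of his results.

\begin{lem}\label{lem:info}
Let $(\sigma,\tau)$ be admissible, with $\sigma,\tau>0$. There is a constant $C$ such that, for every random near pair $(a,b)$ and every $\theta\in[0,1]$, there is a random $C$-tile $T$ containing $(a,b)$ with
\[
\theta\,I(T;b\mid a)+(1-\theta)\,I(T;a\mid b)\ \le\ (\theta\sigma+(1-\theta)\tau)\log\tfrac1\delta+C.
\]
\end{lem}

\begin{proof}
Discard the elements that are in no near pair, so that~\eqref{eq:G} applies. Let $X=[x_a]$ and $Y=[y_b]$. Then $G(X,Y)\le32\delta$. Define
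\[
T_\infty=\{a':G(x_{a'},Y)\le32\delta\}\times\{b':[y_{b'}]=Y\}.
\]
This is an $O(1)$-tile containing $(a,b)$, and it is a function of $Y$. So $I(T_\infty;a\mid b)=0$ and $I(T_\infty;b\mid a)\le H(Y\mid X)$.

By symmetry assume $\theta\le1/2$. If $\theta=0$, take $T_\infty$. Otherwise put $\lambda=(1-\theta)/\theta\ge1$, and call $I(T;b\mid a)+\lambda I(T;a\mid b)$ the \emph{price} of $T$. We need a tile of price at most $(\sigma+\lambda\tau)\log\frac1\delta+O(1)$. By Lemma~\ref{lem:flag}, $H(Y)\le\frac d2\log\frac1\delta+O(1)$, so $T_\infty$ suffices when $\lambda\tau\ge d/2$. We may thus assume that $\lambda$ is bounded by a constant. Choose $g\ge2$ with $\binom g2\le\lambda\le\binom{g+1}2$.

Let $X_1=X$. Given $(a,b)$, draw $X_2,\dots,X_{g+1}$ independently from the conditional law of $X$ given $Y$. The $X_i$ are then independent and identically distributed given $Y$. Set
\[
Z_k=\big[(X_1+\dots+X_k)/k\big]\qquad(1\le k\le g+1).
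\]
By Lemma~\ref{lem:avg}, $G(Z_k,\cdot)$ is within a constant factor of $\sum_{i\le k}G(X_i,\cdot)$. Hence, for a suitable constant $c$, the tuple $(Z_1,\dots,Z_{g+1},Y)$ is a flag, and
\[
T_k=\{a':x_{a'}\preceq_cZ_k\}\times\{b':G(Z_k,y_{b'})\le c\delta\}
\]
is a $(c^2+1)$-tile containing $(a,b)$. Lemma~\ref{lem:flag} gives
\begin{equation}\label{eq:H}
H(Z_1,\dots,Z_{g+1},Y)\le\tfrac d2\log\tfrac1\delta+O(1).
\end{equation}

The tile $T_k$ is a function of $Z_k$, which depends on $(a,b)$ only through $(X,Y)$. Consequently
\[
I(T_k;b\mid a)\le I(Z_k;Y\mid X)\le I(X_2,\dots,X_k;Y\mid X_1)\le(k-1)\,I(X;Y),
\]
where the last step uses conditional independence given $Y$. In the same way $I(T_k;a\mid b)\le I(Z_k;X_1\mid Y)$, and by symmetry this equals $I(Z_k;X_k\mid Y)$. Given $Y$, the variable $X_k$ is independent of $Z_{<k}=(Z_1,\dots,Z_{k-1})$. Therefore
\[
I(T_k;a\mid b)\le I(Z_k;X_k\mid Y,Z_{<k})\le H(Z_k\mid Y,Z_{<k}).
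\]

Now average the prices. Give weight $\lambda$ to $T_\infty$, weight $1$ to each of $T_1,\dots,T_g$, and weight $\omega=(\lambda-\binom g2)/g\in[0,1]$ to $T_{g+1}$. Since $\binom g2+\omega g=\lambda$, the weighted sum of the prices is at most
\[
\lambda H(Y\mid X)+\lambda I(X;Y)+\lambda\sum_{k=1}^{g+1}H(Z_k\mid Y,Z_{<k})=\lambda H(Z_1,\dots,Z_{g+1},Y).
\]
The total weight is $\lambda+g+\omega=\lambda/v_g(\lambda)$. By~\eqref{eq:H}, one of the tiles has price at most $\frac d2v_g(\lambda)\log\frac1\delta+O(1)$. Admissibility completes the proof.
\end{proof}

\begin{lem}\label{lem:dense}
Every admissible pair is dense.
\end{lem}

\begin{proof}
The factor $N^\alpha$ in~\eqref{eq:dense} absorbs a small increase in $\sigma$ and $\tau$, so assume that both are positive. Apply Lemma~\ref{lem:info} to a uniformly random $(a,b)\in E$. Let $J=\lfloor\log(1/\Pr[a\mid T])\rfloor$, truncated at $\lceil\log N\rceil$. If $J$ is below the truncation level, let $A'$ consist of the constraints $a'$ of $T$ with $\Pr[a'\mid T]>2^{-J-1}$. Otherwise let $A'$ be all the constraints of $T$. In both cases $a\in A'$ and $|A'|\le2^{J+1}$, so $\mathbb E\log|A'|\le H(a\mid T)+1$. Define $J'$ and $B'$ similarly.

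The tile $T'=A'\times B'$ contains $(a,b)$ and is determined by $(T,J,J')$. Hence
\[
\mathbb E\log|E\cap T'|\ge H(a,b\mid T,J,J')\ge H(a,b\mid T)-O(1+\log\log N).
\]
Since $\log|E|=H(a,b)$ and $\log|A|\ge H(a)$, we obtain
\[
\mathbb E\log\frac{|A'|/|A|}{|E\cap T'|/|E|}\ \le\ I(T;a,b)-I(T;a)+O(1+\log\log N).
\]
The difference on the right is $I(T;b\mid a)$. The symmetric bound holds for $B'$. Add the two bounds with weights $\theta$ and $1-\theta$. Some outcome is no larger than the mean, and it satisfies~\eqref{eq:dense}.
\end{proof}

\subsection{From Dense Tiles to Covers.}

We assemble a cover by iterative reweighting, as in~\cite{CW}. Each tile receives two labels, recording its charge to space and to query time.

\begin{lem}\label{lem:cover}
Let $(\sigma,\tau)$ be dense and let $\beta>0$. There is a constant $C$ such that, for every configuration, every $\delta$, every $N\ge|A||B|/\delta$, and every $\theta\in[0,1]$, the near pairs can be covered by at most $N$ $C$-tiles with integer labels $0\le i_T,j_T\le C\log N$ satisfying:
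\begin{enumerate}
\item[(a)] $\sum_{T\ni a}2^{-i_T}\le1$ for each $a\in A$, and $\sum_{T\ni b}2^{-j_T}\le1$ for each $b\in B$;
\item[(b)] $\theta i_T+(1-\theta)j_T\le(\theta\sigma+(1-\theta)\tau)\log\frac1\delta+\beta\log N+C$ for each $T$.
\end{enumerate}
\end{lem}

\begin{proof}
We add tiles one at a time. Let $E$ be the set of near pairs not yet covered. Let $\ell(a)$ be the current value of $\sum_{T\ni a}2^{-i_T}$, let $\Phi=\sum_a2^{\ell(a)}$, and set
\[
w(a)=\frac{2^{\ell(a)}}\Phi+\frac{\deg_E(a)}{|E|}.
\]
Define $w$ on $B$ likewise. The weights on each side sum to $2$, and the endpoints of $E$ have weight at least $1/N$. So there are sets $A_1\subseteq A$ and $B_1\subseteq B$, on each of which $w$ varies by a factor of at most $2$, that span an $\Omega(1/\log^2N)$ fraction of $E$. Apply~\eqref{eq:dense} to these sets and pairs, with $\alpha=\beta/2$. We have $w(A')\le4|A'|/|A_1|$, and similarly for $B'$. We thus get a tile $T=A'\times B'$ for which $\mu=|E\cap T|/|E|$ satisfies
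\[
\mu\ \ge\ \Omega\big(N^{-\beta/2}\log^{-2}N\big)\cdot\delta^{\theta\sigma+(1-\theta)\tau}\,w(A')^\theta\,w(B')^{1-\theta}.
\]
Label it with $i_T=\lceil\log(w(A')/\mu)\rceil$ and $j_T=\lceil\log(w(B')/\mu)\rceil$. The labels are $O(\log N)$, and they are nonnegative because $w(A'),w(B')\ge\mu$.

Since $2^x\le1+x$ on $[0,1]$, adding $T$ multiplies $\Phi$ by at most $1+2^{-i_T}w(A')\le1+\mu$. It multiplies $|E|$ by $1-\mu$, so the values of $\mu$ sum to at most $1+\ln N$ over the whole process. At the end $\Phi\le eN^2$, and every $\ell(a)$ is $O(\log N)$. The same holds for $B$. Adding $\log\log N+O(1)$ to all labels yields~(a), and~(b) holds for large enough $C$.
\end{proof}

\section{The Data Structure}\label{s:ds}

Consider a family of affine functions $\ell_a(y)=u_a-\ang{x_a,y}$ on $\RE^d$, and identify each $a$ with the point $(x_a,u_a)\in\RE^{d+1}$. Given a query $y$, let $\gap(a)$ be the amount by which $\ell_a(y)$ exceeds the minimum over the family. This extends to an affine function on $\RE^{d+1}$. The query is \emph{valid} if every member of the family has gap at most $1$.

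\begin{lem}\label{lem:ds}
Let $(\sigma,\tau)$ be dense and let $\alpha>0$. In $O(n/\eps^{\sigma+\alpha})$ time and space, $n$ affine functions can be preprocessed so that, for any valid query, a member of gap at most $\eps$ is found in $O(1/\eps^{\tau+\alpha})$ time. Moreover, there are simplices, with lists of members lying in them and of total length $O(n/\eps^{\sigma+\alpha})$, such that for each valid query $O(1/\eps^{\tau+\alpha})$ of the lists cover the family and their simplices satisfy $\gap\ge-\eps$.
\end{lem}

The structure is a tree. Each node looks at its subproblem at a fixed constant resolution, covers the result by tiles, and recurses on each tile after rescaling. A similar rescaling of caps is used for $\eps$-kernels in~\cite{AFM17b}.

\subsection{Construction.}

Fix a small $\beta>0$, and take $C$ from Lemma~\ref{lem:cover}. Then fix a small constant $\delta$ with $\rho=(4C+2)\delta<1$. Put $N=\delta^{-(2d+6)}$, and define the budgets
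\[
i^*=\lceil\sigma\log\tfrac1\delta+\beta\log N+C\rceil,\qquad j^*=\lceil\tau\log\tfrac1\delta+\beta\log N+C\rceil.
\]
A node $\nu$ at depth $k$ has a \emph{scale} $w=\rho^k$, a nonempty set $A_\nu$ of members, and a vector $e\in\mathbb Z_{\ge0}^2$ recording how far its path has exceeded the budgets. The root has all the members and $e=0$. The last level is the least $h$ with $\rho^h\le\eps$. Each node is processed as follows.

\begin{enumerate}
\item Choose an affine basis $a_0,\dots,a_r$ of $A_\nu$, each time taking the member farthest from the affine hull of those already chosen. Every $a\in A_\nu$ then has affine coordinates $\xi(a)$ with $\|\xi(a)\|_1\le c$, for a constant $c$ depending only on $d$.
\item Split $A_\nu$ into \emph{classes} using a grid in the coordinates $\xi$ whose cells have $\ell_1$-diameter $\delta$. Store one \emph{representative} from each class. At depth $h$, stop here.
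\item For $b=(y,v)$ let $s(a,b)=\ell_a(y)+v$, and call $(s(a_j,b))_{j\le r}$ the \emph{signature} of $b$. Place a grid of side at most $\delta w/c$ on $[0,2w]^{r+1}$. For each closed cell, use linear programming to find a point $b'$, if one exists, with signature in the cell and with $0\le s(a',b')\le2w$ for all representatives $a'$.
\item The representatives and the points $b'$ form a configuration once the slacks are divided by $2w$. Each side has $O(1/\delta^{d+2})$ elements. Take a cover from Lemma~\ref{lem:cover}, with $2\delta$ in place of $\delta$ and with $\theta=e_1/(e_1+e_2)$, or $\theta=1/2$ if $e=0$. Its labels satisfy
\begin{equation}\label{eq:budget}
\ang{e,\,(i_T-i^*,\,j_T-j^*)}\le0.
\end{equation}
\item Create one child for each tile $T$. It receives the classes whose representatives are in $T$. Its vector is the coordinatewise positive part of $e+(i_T-i^*,j_T-j^*)$.
\end{enumerate}

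The configuration in Step~4 has constant size and the labels are bounded. So a labeled cover satisfying~\eqref{eq:budget} and Lemma~\ref{lem:cover}(a) can be found by exhaustive search in constant time. A node therefore takes $O(|A_\nu|)$ time to build and $O(1)$ space to store.

\subsection{Query Processing.}

A valid query $y$ visits the tree level by level. We maintain two invariants. First, all members of a visited node have gap at most its scale. Second, at each level some visited node contains a member of gap zero. Both hold at the root.

Consider a level of scale $w$. In a visited node the basis points have gaps in $[0,w]$, so the gap varies by at most $\delta w$ over the grid cell of any class. Let $\hat m$ be the least value of $\ell_{a'}(y)$ over all representatives of all visited nodes on this level. It exceeds the true minimum by at most $\delta w$. Thus $b=(y,\delta w-\hat m)$ satisfies
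\[
\gap(a)\le s(a,b)\le\gap(a)+\delta w\qquad\text{for all }a.
\]
In each visited node, $b$ is a solution of the linear program for the cell containing its signature. So a point $b'$ is stored for that cell, and $|s(a,b)-s(a,b')|\le\delta w$ for all $a\in A_\nu$. We visit the children whose tiles contain $b'$.

Let $a$ belong to such a child, and let $a'$ be its representative in the parent. Then $s(a',b')\le4C\delta w$, so $\gap(a)\le(4C+2)\delta w=\rho w$. This proves the first invariant. Next, suppose that a class of a visited node passes to no visited child. Then its representative $a'$ is not near $b'$, that is, $s(a',b')>4\delta w$. It follows that $\gap(a')>2\delta w$, so the gap is positive on the whole grid cell of the class. This proves the second invariant. At depth $h$ we return any representative of a visited node.

For the certificates, triangulate the grid cell of each class of each node into $O(1)$ simplices, and distribute the class among them. Every member lies either in a class of a visited node that passes to no visited child, or in a class of a visited node of depth $h$. The gap is positive on cells of the first kind and at least $-\eps$ on cells of the second. Hence $O(1)$ simplices per visited node suffice.

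\subsection{Storage Space and Query Time.}

The choice of $\theta$ follows Blackwell's approachability strategy~\cite{Bla}. By~\eqref{eq:budget} and the boundedness of the labels, $\|e\|^2$ grows by $O(1)$ from parent to child. At depth $k$ we therefore have $\|e\|=O(\sqrt k)$. Along a path of length $k$, the labels $i_T$ sum to at most $ki^*+e_1$, and the labels $j_T$ to at most $kj^*+e_2$.

Fix a member $a$. By Lemma~\ref{lem:cover}(a) and induction, the sum of $2^{-\sum i_T}$ over the paths to depth-$k$ nodes containing $a$ is at most $1$. So there are at most $2^{ki^*+O(\sqrt k)}$ such nodes. For the same reason, a query visits at most $2^{kj^*+O(\sqrt k)}$ nodes of depth $k$.

Now $h\le1+\log(1/\eps)/\log(1/\rho)$. As $\delta\to0$, the ratios $i^*/\log(1/\rho)$ and $j^*/\log(1/\rho)$ tend to $\sigma+(2d+6)\beta$ and $\tau+(2d+6)\beta$. Choosing first $\beta$ and then $\delta$ small enough, we get $\sum_\nu|A_\nu|=O(n/\eps^{\sigma+\alpha})$, and a query visits $O(1/\eps^{\tau+\alpha})$ nodes. This proves Lemma~\ref{lem:ds}.

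\begin{lem}\label{lem:apm}
If $(\sigma,\tau)$ is dense, then the data structure and the certificate scheme described in Theorem~\ref{thm:main} exist. In particular, $(\sigma,\tau)$ is feasible.
\end{lem}

\begin{proof}
Queries beyond a constant distance from the origin are rejected at once. Any other query is $q=\lambda q'$, where $0\le\lambda=O(1)$ and $q'$ lies on a facet of the cube $[-1,1]^{d+1}$. On each facet, the functions $-\ang{p,q'}$ for $p\in P$ are bounded affine functions of $d$ variables. After scaling by a constant, all queries are valid. Apply Lemma~\ref{lem:ds} to each facet, with $\eps$ reduced by a constant factor. This yields a point $p\in P$ that maximizes $\ang{p,q}$ to within $\eps$, and we accept if $\ang{p,q}\le1$. For $q\in K$, the simplices of Lemma~\ref{lem:ds} lie in the halfspace $\ang{p,q}\le1+\eps$.
\end{proof}

Lemmas~\ref{lem:dense} and~\ref{lem:apm} establish Theorem~\ref{thm:curve}(a).

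\section{Lower Bounds}\label{s:lower}

\subsection{From Certificates to Tiles.}

A simplex gives a nonnegative factorization of slacks, and such factorizations lead to rectangles, as in~\cite{Yan}. The next lemma, like the normalization in Lemma~\ref{lem:canon}, does not require $B$ to be finite. Let $\Lambda=\log^{d+2}(1/\delta)$.

\begin{lem}\label{lem:cert}
Every configuration has an associated well-rounded polytope with $|A|+2d+2$ halfspaces and the following property. If it has a certificate scheme for $\eps=\delta$ of size $S$, weight $W$, and cost $t$, then the near pairs can be covered by $O(S\Lambda)$ $O(1)$-tiles $A'\times B'$, with $\sum|A'|\le W$ and with each $b$ in $O(t\Lambda)$ tiles.
\end{lem}

\begin{proof}
In canonical form, put $p_a=(x_a,2-u_a)$ and $q_b=(y_b,1)/(v_b+2)$. Then $1-\ang{p_a,q_b}=s(a,b)/(v_b+2)$. Let $P$ consist of the points $p_a$ and the $2d+2$ points at distance $1/2$ from the origin on the coordinate axes. The polytope is well rounded and contains every $q_b$. The affine function $\varphi_b(p)=1+\delta-\ang{p,q_b}$ is nonnegative on the simplices that certify $q_b$, and
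\begin{equation}\label{eq:phi}
\varphi_b(p_a)=\Theta(s(a,b)+\delta).
\end{equation}

Consider a pair $(\Delta,L)$, and let $U$ be the set of queries whose certificate uses it. Assume that $U\ne\emptyset$. Let $\pi_j$ be the vertices of $\Delta$, let $\xi_j(a)\ge0$ be the barycentric coordinates of $p_a\in L$, and put $\gamma_j=\sup_{b\in U}\varphi_b(\pi_j)$. For $b\in U$,
\[
\varphi_b(p_a)=\sum_j\xi_j(a)\varphi_b(\pi_j)
\]
is a sum of at most $d+2$ nonnegative terms. Hence $\xi_j(a)\gamma_j=O(1)$. Group the points $p_a$ of $L$ according to which of the intervals $[0,\delta],(\delta,2\delta],(2\delta,4\delta],\dots$ contains $\xi_j(a)\gamma_j$, for each $j$. There are $O(\Lambda)$ groups. If $a$ and $a'$ are in the same group, then term by term we get $\varphi_b(p_{a'})\le2\varphi_b(p_a)+(d+2)\delta$. By~\eqref{eq:phi}, a group forms an $O(1)$-tile with the queries of $U$ that are near at least one of its members. These tiles cover all near pairs, because the lists used by each query cover $P$.
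\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:apm}, it remains to show that a feasible pair is dense. Apply Lemma~\ref{lem:cert} with $W=O(|A|/\delta^{\sigma+\alpha})$ and $t=O(1/\delta^{\tau+\alpha})$. For any nonempty set $E$ of near pairs, the fractions $|E\cap T|/|E|$ sum to at least $1$ over the tiles. By H\"older's inequality,
\[
\sum_T\left(\frac{|A'|}{|A|}\right)^{\theta}\left(\frac{|B'|}{|B|}\right)^{1-\theta}\le\left(\frac W{|A|}\right)^\theta O(t\Lambda)^{1-\theta}=O\!\left(\frac{N^{2\alpha}}{\delta^{\theta\sigma+(1-\theta)\tau}}\right).
\]
Some tile therefore satisfies~\eqref{eq:dense} with $2\alpha$ in place of $\alpha$. So the feasible pairs are exactly the dense ones, and these form a convex symmetric set.
\end{proof}

\subsection{Hard Polytopes.}

To prove Theorem~\ref{thm:curve}(b), we follow the method of Chazelle~\cite{Chz} for simplex range searching, including his use of scattered point sets.

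\begin{lem}\label{lem:scatter}
For fixed $D$ and all large $k$, there is a set of $k$ points in $[0,1]^D$ such that any $j\ge c\log k$ of them have a convex hull of volume $\Omega(j/k)$. Here $c$ depends only on $D$.
\end{lem}

\begin{proof}
Choose the points uniformly at random. The hull of any subset lies in a constant dilate of its largest simplex. Condition on any $D+1$ of the points, and let $V$ be the volume of the dilate of their simplex. By the Chernoff bound, this dilate contains more than $6kV+(D+2)\log k$ other points with probability at most $k^{-D-2}$. Take a union bound over the simplices.
\end{proof}

Let $\FF$ be the reals, complex numbers, quaternions, or octonions, of real dimension $\kappa$. Let $r=\lfloor d/d_0\rfloor$, which we may assume is positive. A constraint is a tuple $(z_i,w_i)_{i\le r}$ with $z_i\in\FF^g$ and $w_i\in\FF^m$. A query is a tuple $(R_i,o_i)_{i\le r}$, where $R_i$ is an $m\times g$ matrix over $\FF$ and $o_i\in\FF^m$. All coordinates will be bounded. The slack is a small constant multiple of
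\[
\sum_{i=1}^r\|w_i-R_iz_i-o_i\|^2.
\]
To check that this is a configuration in dimension $d$, expand one summand as
\[
\|w\|^2+\|o\|^2-2\ang{w,o}-2\ang{w,Rz}+2\ang{o,Rz}+\|Rz\|^2.
\]
The first two terms contribute to $u_a$ and $v_b$. The next three are real-linear in $o$, $R$, and $z$, respectively, with coefficients that depend only on the other party. They take $\kappa m$, $\kappa mg$, and $\kappa g$ coordinates. For $\kappa\le4$, the last term is real-linear in the Hermitian matrix $R^*R$, and it takes $g+\kappa\binom g2$ coordinates. For $\kappa=8$ and $g=1$ it equals $\|R\|^2|z|^2$, since the octonion norm is multiplicative, and it takes one. The total is $d_0$ per summand.

\begin{proof}[Proof of Theorem~\ref{thm:curve}(b)]
Let $(\sigma,\tau)$ be weakly feasible, let $\alpha>0$, and let $\delta$ be small. Write $h=\sqrt\delta$, $d_z=\kappa gr$, and $d_w=\kappa mr$. Put
\[
t=\delta^{-\tau-2\alpha},\qquad j_0=\log^2(1/\delta),\qquad k=\lceil2tj_0\rceil.
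\]
Let $z=(z_i)$ range over a set of $k$ points of $[0,1]^{d_z}$ given by Lemma~\ref{lem:scatter}. Independently, let $w=(w_i)$ range over a grid of spacing $\Theta(h)$ in a large fixed ball. There are $n=\Theta(kh^{-d_w})$ constraints. The queries fill the unit cube, with Lebesgue measure. If the grid is fine enough, then for each query, each of the $k$ values of $z$ occurs in a near constraint.

By Lemma~\ref{lem:cert}, the near pairs are covered by $O(n\Lambda/\delta^{\sigma+\alpha})$ tiles, with each query in at most $t$ of them. Let $j(T)$ be the number of distinct values of $z$ in the tile $T$. For each query, the values $j(T)$ of its tiles sum to at least $k$. Tiles with $j(T)<j_0$ contribute at most $k/2$. Integrating over the queries gives
\begin{equation}\label{eq:count}
\frac k2\ \le\sum_{T:\,j(T)\ge j_0}j(T)\,\vol(B'_T),
\end{equation}
where $B'_T$ is the closure of the query side of $T$.

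Fix a tile with $j=j(T)\ge j_0$. Let $Q$ be the convex hull of its values of $z$, and let $Q_i$ be the projection of $Q$ to the $i$th block. Then $\prod_i\vol(Q_i)\ge\vol(Q)=\Omega(j/k)$. On the tile we have $\|w_i-R_iz_i-o_i\|=O(h)$. Comparing two constraints and two queries gives
\[
\|(R_i-R_i')(z_i-z_i')\|=O(h).
\]
Take real parts. The conjugate of each row of $R_i-R_i'$, viewed in $\RE^{\kappa g}$, has inner product $O(h)$ with every edge of a largest simplex in $Q_i$. So each of the $m$ rows of $R_i$ is confined to a parallelepiped of volume $O(h^{\kappa g}/\vol(Q_i))$. Once the matrices are fixed, $(o_i)$ is confined to a ball of volume $O(h^{d_w})$. Therefore
\[
j\,\vol(B'_T)=O\big(j\,h^{d_w}(h^{d_z}k/j)^m\big)=O\big(j_0\,h^{d_w}(h^{d_z}t)^m\big),
\]
using $m\ge1$ and $j\ge j_0$. Substitute this and $n=\Theta(kh^{-d_w})$ into~\eqref{eq:count}. We find that
\[
1=O\big(\Lambda\,j_0\,\delta^{-\sigma-\alpha}\,t^m\,h^{md_z}\big).
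\]
Letting $\delta\to0$ and then $\alpha\to0$ gives $\sigma+m\tau\ge md_z/2=\kappa mgr/2$.
\end{proof}

\subsection{Comparing the Bounds.}

\begin{proof}[Proof of Theorem~\ref{thm:curve}(c)]
Feasibility is symmetric and implies weak feasibility, so we may assume that $\sigma\ge\tau$ and that the pair is weakly feasible. Let $L(\lambda)=2(\sigma+\lambda\tau)/d$. Since $\tau+\lambda\sigma\ge\sigma+\lambda\tau$, it suffices to show that $1.1\,L(\lambda)\ge v(\lambda)$ for all $\lambda\ge1$. For fixed $\kappa$, $m$, and $g$, part~(b) gives, as $d\to\infty$,
\[
L(m)\ \ge\ (1-o(1))\Big(1+\frac1g+\frac{g+1}{2m}+\frac1{\kappa m}\Big)^{-1}.
\]
For $m=1$ take $\kappa=8$. The bound tends to $8/25=0.96\,v(1)$, since $v(1)=1/3$. For $m\ge2$ take $\kappa=4$. Because $4m/v_g(m)=4m+4m/g+2g+2\ge18$, the limit is at least $\frac{18}{19}v_g(m)$. The function $L$ is nondecreasing, while $v\le1$ and $v(m)\to1$, so only finitely many $m$ need be considered. Thus for large $d$ we have $L(m)\ge0.94\,v(m)$ at every integer $m\ge1$.

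It remains to interpolate. With $b=g/2$, the function $v_g(\lambda)$ is a constant multiple of $\lambda/(\lambda+b)$. On $[m,m+1]$, its chord falls short of it by the relative amount
\[
\frac b{(m+b)(m+1+b)}\cdot\frac{(\lambda-m)(m+1-\lambda)}\lambda.
\]
Each factor is at most $3-2\sqrt2$, so the product is less than $0.03$. As $L$ is affine, $L(\lambda)\ge0.94\cdot0.97\,v_g(\lambda)>v_g(\lambda)/1.1$ for every $g\ge2$.
\end{proof}

\section{Approximate Nearest-Neighbor Searching}\label{s:ann}

We now prove Theorem~\ref{thm:ann}. Given a set $X$ of $n$ points and a query $q$ at distance $r$ from $X$, the task is to return a point of $X$ within distance $(1+\eps)r$ of $q$.

\subsection{The Reduction.}

The reduction is a variant of the one in~\cite{AFM18}. It uses two standard structures, each of size $O(n)$ and built in $O(n\log n)$ time. The first returns a point within distance $2r$ of $q$ in $O(\log n)$ time~\cite{AMNSW}. The second is a compressed quadtree that, given a dyadic cube $Q$, finds in $O(\log n)$ time the node whose point set is $X\cap Q$, or reports that this set is empty~\cite[Chapter~2]{Har11}.

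Assume that $X\subset[0,1)^d$, and let $h=\log(1/\eps)+O(1)$ be an integer. For a dyadic cube $Q$ of side $2^j$, let $X_Q$ contain one point of $X$ from each nonempty dyadic subcube of side $2^{j-h}$. Let $n_j$ be the number of nonempty cubes of side $2^j$. Then
\[
\sum_{Q:\,|X_Q|\ge2}|X_Q|\ \le\ 2\sum_j(n_{j-h}-n_j)=2h(n-1).
\]
Each internal node of the quadtree corresponds to $h$ of the cubes in this sum, and $X_Q$ can be collected from its subtree in $O(|X_Q|)$ time. For each such cube, store at that node the structure of Lemma~\ref{lem:ds} for the functions
\[
\ell_p(q)=\frac{\|p\|^2-2\ang{p,q}}{4d\cdot4^j}\qquad(p\in X_Q),
\]
with $\eps$ reduced by a constant factor. The lemma applies because feasible pairs are dense. The factor $h$ is absorbed by adjusting $\alpha$.

To answer a query, find $p_0\in X$ with $\|p_0-q\|\le2r$, and stop if $p_0=q$. Otherwise choose $j$ with $2^{j-1}<\|p_0-q\|\le2^j$, so that $2^{j-2}<r\le2^j$. The nearest neighbor lies in one of the $3^d$ dyadic cubes of side $2^j$ around $q$. All distances from $q$ to these cubes are at most $2\sqrt d\,2^j$, so $q$ is a valid query for each of them. From each nonempty cube take the answer of its structure, or any of its points if $|X_Q|=1$, and return the closest. Passing to $X_Q$ changes distances by at most $\sqrt d\,2^{j-h}$, and an error $\eps'$ in $\ell_p$ changes squared distances by at most $64d\,\eps'r^2$. With suitable constants, the result is an $\eps$-approximate nearest neighbor.

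\subsection{The Converse.}

A certificate scheme for nearest neighbors consists of simplices with lists, as before, on the lifted points $(p,\|p\|^2)$. For each query $q$, the chosen lists must cover all the points, and the chosen simplices must lie in the halfspace
\[
\{(p,z):\ z-2\ang{p,q}+\|q\|^2\ge(1-\eps)r^2\}.
\]
Suppose that, for every $\alpha>0$, all $n$-point sets in $\RE^{d+1}$ have such schemes of weight $O(n/\eps^{\sigma+\alpha})$ and cost $O(\log n+1/\eps^{\tau+\alpha})$. Given a configuration in canonical form, define points of $\RE^{d+1}$ by
\[
p_a=\Big(x_a,\ \sqrt{d+3+u_a-\|x_a\|^2}\Big),\qquad q_b=(y_b/2,\ 0).
\]
Then $\|p_a-q_b\|^2=s(a,b)+c_b$, where $c_b=d+3+\|y_b\|^2/4-v_b$ lies between $2$ and a constant. Take $\eps=\delta$, and let $b$ belong to a near pair. The halfspace of $q_b$ is given by an affine function $\varphi_b\ge0$ whose value at the lift of $p_a$ is
\[
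s(a,b)-\min_{a'}s(a',b)+\delta r^2=\Theta(s(a,b)+\delta).
\]
This is~\eqref{eq:phi}, so the proof of Lemma~\ref{lem:cert} applies, with one more vertex per simplex. As in the proof of Theorem~\ref{thm:main}, it follows that $(\sigma,\tau)$ is dense, since $N^\alpha$ absorbs the logarithmic factors. Hence the pair is feasible, and Theorem~\ref{thm:ann} is proved.

\end{document}
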